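\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
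\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title[Localization at polynomial disorder]{Localization in Fock space at a disorder polynomial in the number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $N$ interacting spinless fermions in a random potential on $\Z$ are localized at all energies once the disorder $\lambda$ exceeds a fixed power of $N$. The eigenfunctions decay at a rate independent of $N$, and any given configuration is, with high probability, close to an exact eigenvector. The last property requires $\lambda\gg N$. In every dimension we prove localization of $N$ fermions or bosons for $\log\lambda\ge CN^{1/3}(\log N)^{2/3}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A system of $N$ particles with a short range interaction in a random potential is localized if the disorder $\lambda$ is large enough, depending on $N$. This was proved by Chulaevsky and Suhov \cite{CS1,CS2} and by Aizenman and Warzel \cite{AW}. Klein and Nguyen \cite{KN} obtained it from a bootstrap multiscale analysis, and decay in the symmetrized distance was established for smooth densities in \cite{CS3,BM}. These proofs are inductions on $N$, and the estimates deteriorate at each step. The starting hypothesis of \cite{KN} asks for probabilities smaller than $N^{-dN^2}$, and the explicit constants in \cite{BM} require $\log\lambda$ to be exponentially large in $N$. How the threshold grows with $N$ is singled out as an important question in \cite{CS2}, and the loss in the localization length is pointed out in \cite{AW}. The physical theory of localization in Fock space \cite{AGKL,BAA} suggests that a power of $N$ should be enough.

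In this article we prove that a power of $N$ is enough for spinless fermions in one dimension. The model includes the XXZ and Heisenberg chains in a random field, with $N$ flipped spins. The result covers all energies and all initial configurations, however dense, on the infinite lattice and for all times. In higher dimensions we obtain a threshold whose logarithm is, up to logarithmic factors, $N^{1/3}$.

The other rigorous results on interacting chains are of a different kind. Imbrie's proof of many-body localization \cite{I} assumes a bound on level attraction. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} diagonalize finite chains that contain no resonance, and deduce subdiffusive transport. Elgart and Klein \cite{EK2} treat the XXZ chain in fixed energy intervals. We do not obtain a threshold independent of $N$, so we do not prove localization at positive density in infinite volume.

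The model is the following.

\begin{definition}\label{defmodel}
The $n$-particle Anderson model for fermions (for bosons) is the restriction of
\begin{equation}
H=H^{(n)}_{\omega}=-\Delta+\lambda V+U
\end{equation}
to the antisymmetric (symmetric) functions in $\ell^2(\Z^{nd})$. Here $\lambda\ge1$, and:
\begin{enumerate}[(i)]
\item $\Delta$ is the adjacency operator of $\Z^{nd}$.
\item $V(x_1,\dots,x_n)=\sum_i\omega_{x_i}$, where the $\omega_u$, $u\in\Z^d$, are independent and have a common density $\rho$, bounded and compactly supported.
\item $U(x_1,\dots,x_n)=\sum_{i<j}\widetilde U(x_i-x_j)$, where $\widetilde U$ is real and even, and $\widetilde U(u)=0$ for $\norm u_\infty>r_0$, with $r_0\in\N$.
\end{enumerate}
\end{definition}

Our notation is as follows.
\begin{enumerate}[(i)]
\item Distances in $\Z^d$ are taken in the sup norm $\norm\cdot$. A box of side $L\in\N$ is a translate of $\{1,\dots,L\}^d$.
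\item A configuration $\x=\{x_1,\dots,x_n\}$ is an unordered $n$-tuple of sites, distinct in the case of fermions. We also regard it as the vector of its occupation numbers $\x(u)$, and set $\norm\x=\max_i\norm{x_i}$. The configurations in $\Lambda\subseteq\Z^d$ form the set $\cX_n(\Lambda)$. The Hilbert space is $\ell^2(\cX_n(\Z^d))$, with basis $\{\delta_\x\}$.
\item Two configurations are adjacent if they differ by one nearest neighbor hop. The symmetrized distance is
\[
d_S(\x,\y)=\min_{\pi}\max_i\norm{x_i-y_{\pi(i)}},
\]
where $\pi$ runs over permutations. It dominates the Hausdorff distance.
\item For a set $A$ of configurations, $P_A$ is the projection onto $\ell^2(A)$, and $H_A$ is $P_AHP_A$ acting on $\ell^2(A)$. We write $H_\Lambda$ for $H_{\cX_n(\Lambda)}$.
\end{enumerate}

Our main result concerns the chain.

\begin{theorem}\label{thmchain}
Let $d=1$ and $\zeta\in(0,1)$. There are constants $C,c>0$, depending only on $\rho$, $\widetilde U$ and $\zeta$, with the following property. Let $N\ge2$, and suppose
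\[
\lambda\ge N^C\quad\text{(fermions)},\qquad\text{or}\qquad\lambda\ge N^{C\log N}\quad\text{(bosons)}.
\]
Then, for every $n\le N$:
\begin{enumerate}[(i)]
\item \emph{(Anderson localization)} Almost surely $H$ has pure point spectrum, and every eigenfunction satisfies $\abs{\psi(\x)}\le C_\psi\lambda^{-c\norm\x}$.
\item \emph{(Dynamical localization)} For every configuration $\x$ and every $D\ge N^C$,
\begin{equation}\label{dynloc}
\E\Bigl\{\sup_{\abs g\le1}\norm{P_{\{d_S(\x,\cdot)\ge D\}}\,g(H)\delta_\x}\Bigr\}\le e^{-D^\zeta},
\end{equation}
where $g$ runs over Borel functions.
\item \emph{(Localization in Fock space)} For every configuration $\x$,
\begin{equation}\label{freeze}
\E\Bigl\{\sup_{t\in\R}\bigl(1-\abs{\scal{\delta_\x,e^{-itH}\delta_\x}}\bigr)\Bigr\}\le\frac1N .
\end{equation}
\end{enumerate}
\end{theorem}

By Wiener's theorem, (iii) implies that with high probability $\delta_\x$ is close to a single eigenvector of $H$. In one dimension a fixed number of particles is expected to localize at any disorder, possibly on a length exponentially large in $N$. The content of Theorem~\ref{thmchain} is that nothing of this kind happens for up to $\lambda^{1/C}$ fermions.

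\begin{remark}
Polynomial growth is the correct order for (iii). Consider one particle, and let $\psi_t=e^{-it(H-\lambda\omega_0)}\delta_0$, so that $\norm{\psi_t-\delta_0}\le\sqrt2\,t$. With probability at least $c/\lambda$ we have $\lambda\abs{\omega_1-\omega_0}\le1$. The Schr\"odinger equation then gives $\abs{i\partial_t\psi_t(1)+1}\le3t$, so $\abs{\psi_{1/3}(1)}\ge\frac16$. Hence $\E\abs{\psi_{1/3}(0)}\le1-c'/\lambda$. As $N$ particles are moved far apart, their return amplitude at time $\frac13$ approaches a product of $N$ independent copies of $\psi_{1/3}(0)$, up to a phase, because the Dyson expansion in $\Delta$ converges uniformly in $\omega$. The supremum over $\x$ of the left side of \eqref{freeze} is therefore at least $1-e^{-c'N/\lambda}$.
\end{remark}

In arbitrary dimension we prove the following.

\begin{theorem}\label{thmd}
Let $d\ge1$ and $\zeta\in(0,1)$. There is $C=C(d,\rho,\widetilde U,\zeta)$ such that, if $N\ge2$ and
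\begin{equation}\label{third}
\log\lambda\ge CN^{1/3}(\log N)^{2/3},
\end{equation}
the following holds for $n\le N$ fermions or bosons. Almost surely $H$ has pure point spectrum and every eigenfunction satisfies $\abs{\psi(\x)}\le C_\psi\exp(-N^{-C}\norm\x)$. Moreover, \eqref{dynloc} holds for all $\x$ and all $D\ge N^C$.
\end{theorem}

We do not claim that the exponent $\frac13$ is optimal. Both theorems rest on a finite volume criterion, in which it is enough to control the dynamics in one box up to a time that is a power of the dimension of its Hilbert space.

\begin{definition}
Let $m>0$ and $R\in\N$. A box $\Lambda$ is $(m,R)$-slow if, for all $n\le N$, $\x\in\cX_n(\Lambda)$ and $t\in\R$,
\[
\norm{P_{\{d_S(\x,\cdot)\ge R\}}e^{-itH_\Lambda}\delta_\x}\le(1+\abs t)^2e^{-mR}.
\]
\end{definition}

\begin{theorem}\label{criterion}
Given $\zeta\in(0,1)$, there is an integer $C_*=C_*(d,\rho,r_0,\zeta)$ with the following property. Let $N\ge2$, $R,L_0\in\N$ and $m>0$ satisfy
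\begin{equation}\label{crithyp}
N,R\le L_0^{1/C_*},\qquad mR\ge C_*N\log L_0,
\end{equation}
and suppose that a box of side $L_0$ is $(m,R)$-slow with probability at least $1-L_0^{-5d}$. Then for every $n\le N$ the bound \eqref{dynloc} holds for all $\x$ and $D\ge L_0^{C_*}$. Almost surely $H$ has pure point spectrum, and every eigenfunction satisfies $\abs{\psi(\x)}\le C_\psi e^{-m\norm\x/32}$.
\end{theorem}

The multiscale analysis behind Theorem~\ref{criterion} is carried out in Section~\ref{secmsa}. It follows the pattern of \cite{DK,GK}, and like \cite{EK1,BM} it works with eigenfunctions. The difference is that a box is declared good or bad as a subset of $\Z^d$, for all $n\le N$ and all energies at once. Disjoint boxes are then independent, and partially and fully interactive boxes need not be distinguished. The only induction on the number of particles is deterministic (Lemma~\ref{gluing}), and it enlarges lengths by a mere power of $N$.

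The hypothesis of Theorem~\ref{criterion} is verified in Section~\ref{secslow}. For the chain we use a KAM iteration, as in \cite{I,DGHP}. A stronger finite volume statement of this type, for spins with uniformly distributed fields, is \cite[Theorem~1]{DGHP}. We need only $\log N$ steps, which allows a short proof. In higher dimensions we start from a normal form of order $\log\lambda$, of the kind used in \cite{DHMP,MLL}. This reaches times $\exp(c\log^2\lambda)$. To go further we allow resonances, and show that chains of resonant configurations have small affine dimension (Lemma~\ref{rank}). The theorems are proved in Section~\ref{secloc}.

\section{Preliminaries to the multiscale analysis}

From now on $N\ge2$ and $n\le N$. We set $h=2dN$, so that $\norm\Delta\le h$. In this section $\Lambda$ is a box or $\Z^d$, and
\[
B_r(\x)=\{\y\in\cX_n(\Lambda):d_S(\x,\y)\le r\}.
\]
Note that $\#B_r(\x)\le(2r+1)^{dN}$ and $\#\cX_n(\Lambda)\le\abs\Lambda^N$.

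\subsection{Leakage}
Let $A\subseteq\cX_n(\Lambda)$ be finite. Its boundary $\partial A$ consists of the elements of $A$ adjacent to $\cX_n(\Lambda)\setminus A$. The set $A^+$ consists of $A$ and its neighbors in $\cX_n(\Lambda)$. For $\x\in A$ and $T>0$ we define the leakage
\[
b_T(\x,A)=\sup_{\abs t\le T}\norm{P_{\partial A}e^{-itH_A}\delta_\x}.
\]

\begin{lemma}\label{leak}
Let $\x\in A\subseteq A'\subseteq\cX_n(\Lambda)$.
\begin{enumerate}[(i)]
\item For $\abs t\le T$ we have $\norm{e^{-itH_{A'}}\delta_\x-e^{-itH_A}\delta_\x}\le hT\,b_T(\x,A)$.
\item If $\norm{P_{(A'\setminus A)\cup\partial A}\,e^{-itH_{A'}}\delta_\x}\le b$ for $\abs t\le T$, then $b_T(\x,A)\le(1+hT)b$.
\item Let $\x_j\in A_j\subseteq\cX_{n_j}(\Lambda)$, with $\sum_jn_j\le N$. Suppose that the sets of sites occupied by configurations in different $A_j$ are more than $r_0$ apart. Write $\prod_jA_j$ for the set of unions $\bigcup_j\y_j$ with $\y_j\in A_j$. Then $b_T(\bigcup_j\x_j,\prod_jA_j)\le\sum_jb_T(\x_j,A_j)$.
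\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Duhamel's formula, since $(H_{A'}-H_A)P_A=-P_{A'\setminus A}\Delta P_{\partial A}$.

For (ii), the vector $\phi(t)=P_Ae^{-itH_{A'}}\delta_\x$ satisfies $\norm{i\phi'-H_A\phi}\le hb$. Hence $\norm{\phi(t)-e^{-itH_A}\delta_\x}\le hTb$, while $\norm{P_{\partial A}\phi(t)}\le b$.

For (iii), restrict a symmetric or antisymmetric function to the points whose first $n_1$ coordinates belong to the first group, whose next $n_2$ coordinates belong to the second, and so on. This identifies $\ell^2(\prod A_j)$ with $\bigotimes\ell^2(A_j)$, and the Hamiltonian with the sum of the $H_{A_j}$. If $\bigcup\y_j$ is in the boundary of $\prod A_j$, then $\y_j\in\partial A_j$ for some $j$.
\end{proof}

Small leakage replaces the usual decay of the Green's function.

\begin{lemma}\label{local}
Let $\x\in A\subseteq B\subseteq\cX_n(\Lambda)$ with $B$ finite. Let $p\in\N$, $\delta>0$ and $T=3p/\delta$. If $H_\Lambda\psi=E\psi$ and $\dist(E,\sigma(H_B))\ge\delta$, then
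\[
\abs{\psi(\x)}\le\bigl(e^{-p}+2hT\,b_T(\x,A)\bigr)\norm{P_{A^+}\psi}.
\]
\end{lemma}

\begin{proof}
Write $b=b_T(\x,A)$ and $f(u)=\bigl(\frac{\sin(3u/\delta)}{3u/\delta}\bigr)^p$. Then $f(u)=\int e^{-itu}\,d\nu(t)$ for a probability measure $\nu$ on $[-T,T]$, and $\abs{f(u)}\le e^{-p}$ for $\abs u\ge\delta$. Lemma~\ref{leak}(i) gives $\norm{f(H_A-E)\delta_\x}\le e^{-p}+hTb$.

Let $\phi=P_A\psi$. The vector $\xi=(H_A-E)\phi$ is supported in $\partial A$, and $\norm\xi\le h\norm{P_{A^+}\psi}$. We have
\[
\phi=e^{-it(H_A-E)}\phi+i\int_0^te^{-is(H_A-E)}\xi\,ds .
\]
Evaluating at $\x$ and integrating against $\nu$ yields $\abs{\psi(\x)}\le(e^{-p}+hTb)\norm\phi+Tb\norm\xi$.
\end{proof}

\subsection{A Wegner estimate between distant configurations}
The geometric part of the next proof is Chulaevsky's weak separability argument \cite{C,BM}. Counting the roots of a determinant lets us dispense with smoothness of $\rho$.

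\begin{lemma}\label{wegner}
There is $C_1=C_1(d,\rho)$ such that, if $N,r\le L$ and $d_S(\x,\y)>4Nr$, then
\begin{equation}\label{wegeq}
\P\bigl\{\dist\bigl(\sigma(H_{B_r(\x)}),\sigma(H_{B_r(\y)})\bigr)<2\delta\bigr\}\le L^{C_1N}\delta\qquad\text{for all }\delta>0 .
\end{equation}
\end{lemma}

\begin{proof}
Join two of the $2n$ points of $\x$ and $\y$ if they are within distance $2r$. The components have diameter less than $4Nr$, so one of them contains different numbers of points of $\x$ and of $\y$. Let $S$ be its $r$-neighborhood. The number of particles in $S$ is constant on $B_r(\x)$ and on $B_r(\y)$, and the two constants differ.

Let $\xi_1\le\dots\le\xi_K$ be the eigenvalues of $M=H_{B_r(\x)}\otimes1-1\otimes H_{B_r(\y)}$, where $K\le(3L)^{2dN}$. They are Lipschitz in $\omega$. Adding $s$ to every $\omega_u$ with $u\in S$ shifts all of them by the same nonzero integer multiple of $\lambda s$. Hence $\sum_{u\in S}\abs{\partial_{\omega_u}\xi_j}\ge1$ almost everywhere, and the probability in \eqref{wegeq} is at most
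\[
\sum_{u\in S}\sum_{j=1}^K\E\bigl\{1_{\{\abs{\xi_j}<2\delta\}}\abs{\partial_{\omega_u}\xi_j}\bigr\}.
\]
Fix all variables except $\omega_u$. For all but finitely many $a$, $\det(M-a)$ is a nonzero polynomial in $\omega_u$ of degree at most $K$, so $\xi_j=a$ has at most $K$ solutions. By the area formula each expectation is at most $4\delta K\norm\rho_\infty$. Finally, $\abs S\le2N(3L)^d$.
\end{proof}

We call a box $(r,\delta)$-separated if the event in \eqref{wegeq} occurs for no $n\le N$ and no $\x,\y\in\cX_n(\Lambda)$ with $d_S(\x,\y)>4Nr$. We enlarge $C_1$ so that a box of side $L\ge N,r$ fails to be $(r,\delta)$-separated with probability at most $L^{C_1N}\delta$.

\subsection{Eigenfunction correlators}
For a box $\Lambda$, let $\Pi_E$ denote the eigenprojections of $H_\Lambda$, and set $Q_\Lambda(\x,\y)=\sum_E\abs{\scal{\delta_\y,\Pi_E\delta_\x}}$.

\begin{lemma}\label{conf}
Let $\Lambda$ be an $(r,\delta)$-separated box of side $L$. Let $1\le R\le r$, $p\in\N$ and $T=3p/\delta$. Suppose that for every $n\le N$:
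\begin{enumerate}[(i)]
\item $\cX_n(\Lambda)$ carries a pseudometric $\tilde d$ with $\tilde d\le d_S\le\tilde d+r-R$.
\item Every $\x$ lies in a set $A(\x)\subseteq\{\tilde d(\x,\cdot)\le R\}$ with $b_T(\x,A(\x))\le b$.
\end{enumerate}
If $m>0$ and $L^{dN}(e^{-p}+2hTb)\le e^{-m(R+1)}$, then
\[
Q_\Lambda(\x,\y)\le L^{dN}e^{-m(d_S(\x,\y)-6Nr)}\qquad\text{for all }\x,\y\in\cX_n(\Lambda).
\]
\end{lemma}

\begin{proof}
Fix an eigenvalue $E$ and a normalized eigenfunction $\psi$. The set $\cR$ of those $\x$ with $\dist(E,\sigma(H_{B_r(\x)}))<\delta$ has $d_S$-diameter at most $4Nr$. Since $A(\x)\subseteq B_r(\x)$, Lemma~\ref{local} gives, for $\x\notin\cR$,
\[
\abs{\psi(\x)}\le e^{-m(R+1)}\max\{\abs{\psi(\y)}:\tilde d(\x,\y)\le R+1\}.
\]
Iterating, we find that $\cR\ne\emptyset$ and $\abs{\psi(\x)}\le e^{-m\tilde d(\x,\cR)}$. Thus $\norm{\Pi_E\delta_\x}\le e^{-m\tilde d(\x,\cR)}$. Moreover,
\[
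d_S(\x,\y)\le\tilde d(\x,\cR)+\tilde d(\y,\cR)+4Nr+2r .
\]
It remains to sum over at most $L^{dN}$ eigenvalues.
\end{proof}

\section{The multiscale analysis}\label{secmsa}

Given $\zeta$, we choose successively $\beta\in(\zeta,1)$, $\gamma\in(1,\frac32)$ close to $1$, $\tau<1$ close to $1$, and a small $\eps>0$, so that
\begin{equation}\label{param}
\gamma\zeta<\beta,\qquad\gamma\beta<\tau,\qquad1+\beta(\gamma-1)+\eps<\gamma\tau,\qquad6\eps<\min\{1-\tau,\beta\}.
\end{equation}
In this section constants, and the meaning of the word ``large'', depend only on $d,\rho,r_0,\zeta$. They never depend on $N$, $\lambda$ or $m$.

\begin{definition}
A box $\Lambda$ of side $L$ is $m$-localizing if
\[
Q_\Lambda(\x,\y)\le e^{-m(d_S(\x,\y)-L^\tau)}
\]
for all $n\le N$ and all $\x,\y\in\cX_n(\Lambda)$ with $d_S(\x,\y)\ge L^\tau$.
\end{definition}

This event depends only on the $\omega_u$ with $u\in\Lambda$.

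\begin{proposition}\label{msa}
Assume the hypotheses of Theorem~\ref{criterion}, with $C_*$ large, and set $L_{j+1}=\lceil L_j^\gamma\rceil$. Then $\frac m8\ge L_0^{-\eps}$, and for every $j\ge0$ a box of side $L_j$ is $\frac m8$-localizing with probability at least $1-e^{-(L_j/L_0)^\beta}$.
\end{proposition}

\subsection{Confinement in the presence of bad boxes}
The induction step needs three deterministic lemmas. In all of them $\ell$ is large, and
\begin{equation}\label{standing}
N\le\ell^\eps,\qquad m\ge\ell^{-\eps},\qquad R=\lfloor\ell/(10N)\rfloor .
\end{equation}
In particular $R\ge\ell^\tau+r_0+2$. We set
\[
b_0=N(1+hT)\ell^{dN}e^{-m(R-\ell^\tau)}.
\]

\begin{lemma}\label{clusters}
Let $\Lambda$ be $\Z^d$ or a box of side at least $\ell$, and let $\x\in\cX_n(\Lambda)$. If every box of side $\ell$ in $\Lambda$ that contains a particle of $\x$ is $m$-localizing, then $b_T(\x,B_R(\x))\le b_0$.
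\end{lemma}

\begin{proof}
Split $\x$ into clusters $\x_j$ by joining particles within distance $3R$. The $R$-neighborhood of $\x_j$ in $\Lambda$ has diameter less than $3NR<\ell$, so it lies in an $m$-localizing box $\Lambda_j\subseteq\Lambda$ of side $\ell$. Since $Q_{\Lambda_j}$ bounds the kernel of $e^{-itH_{\Lambda_j}}$, Lemma~\ref{leak}(ii) gives $b_T(\x_j,B_R(\x_j))\le b_0/N$. The neighborhoods are more than $R$ apart, and $B_R(\x)=\prod_jB_R(\x_j)$. Now apply Lemma~\ref{leak}(iii).
\end{proof}

Next let $\Lambda$ be a box of side $L\ge\ell$, and let $\cB\subseteq\Lambda$ contain every box of side $\ell$ in $\Lambda$ that is not $m$-localizing. We attach to each configuration a set that it cannot leave. Let $\phi(u)=\dist(u,\cB)$, and let $\phi_1(\x)\le\dots\le\phi_n(\x)$ be the values of $\phi$ at the particles of $\x$. Put $\phi_{n+1}(\x)=\infty$, and define
\[
k(\x)=\min\{k\ge0:\phi_{k+1}(\x)>4(k+1)R\}.
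\]
Let $k=k(\x)$. The $k$ particles closest to $\cB$ form the inner configuration $\x'$, and by minimality they satisfy $\phi\le4kR$. The others form the outer configuration $\x''$, and satisfy $\phi>4(k+1)R$. Let
\[
\Lambda^k=\{u\in\Lambda:\phi(u)\le4kR+R+1\},
\]
let $A'(\x)$ be the connected component of $\x'$ in $\cX_k(\Lambda^k)$, and set
\[
A(\x)=A'(\x)\times B_R(\x'').
\]
Empty factors are omitted. The sites occupied in the two factors are more than $2R-1\ge r_0$ apart.

\begin{lemma}\label{gluing}
For all $n\le N$ and $\x\in\cX_n(\Lambda)$,
\[
b_T(\x,A(\x))\le b_{k(\x)},\qquad\text{where}\quad b_k=\bigl((1+hT)^2L^{dN}\bigr)^kb_0 .
\]
\end{lemma}

\begin{proof}
We use induction on $k=k(\x)$, for all $n$ at once. The outer particles are not in $\cB$, so $b_T(\x'',B_R(\x''))\le b_0$ by Lemma~\ref{clusters}. This settles the case $k=0$.

Let $k\ge1$, and let $\y\in\cX_k(\Lambda)$ lie outside $\cX_k(\Lambda^k)$ or in its boundary. Then $\phi_k(\y)\ge4kR+R+1$. Hence $k(\y)\le k-1$, and the particle of $\y$ farthest from $\cB$ is an outer one. Every configuration in $A(\y)$ therefore has a particle with $\phi>4kR$, so $\x'\notin A(\y)$. We now run the dynamics backward from $\y$. By the induction hypothesis and Lemma~\ref{leak}(i),
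\[
\abs{\scal{\delta_\y,e^{-itH_\Lambda}\delta_{\x'}}}=\abs{\scal{\delta_{\x'},e^{itH_\Lambda}\delta_\y}}\le hT\,b_{k-1}\qquad\text{for }\abs t\le T .
\]
Summing over $\y$ and using Lemma~\ref{leak}(ii), we get
\[
b_T(\x',A'(\x))=b_T(\x',\cX_k(\Lambda^k))\le(1+hT)L^{dN}hT\,b_{k-1}.
\]
By Lemma~\ref{leak}(iii), $b_T(\x,A(\x))\le b_0+(1+hT)L^{dN}hT\,b_{k-1}\le b_k$.
\end{proof}

\begin{lemma}\label{step}
Assume \eqref{standing}, and let
\[
L=\lceil\ell^\gamma\rceil,\qquad J=\lceil4(L/\ell)^\beta\rceil,\qquad r=R+5J\ell,\qquad\delta=e^{-2L^\beta}.
\]
Suppose that a box $\Lambda$ of side $L$ is $(r,\delta)$-separated, and does not contain $J$ disjoint boxes of side $\ell$ that fail to be $m$-localizing. Then $\Lambda$ is $m(1-\ell^{-\eps})$-localizing.
\end{lemma}

\begin{proof}
Take a maximal disjoint family of boxes of side $\ell$ in $\Lambda$ that are not $m$-localizing. Let $\cB$ be the union of their $\ell$-neighborhoods in $\Lambda$, and let $K_i$ be their $2\ell$-neighborhoods. There are fewer than $J$ sets $K_i$, each of diameter at most $5\ell$. Since $4NR+R+2\le\ell/2$, any two neighboring sites of $\Lambda^N$ lie in a common $K_i$.

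Let a step from $u$ to $v$ cost nothing if $u$ and $v$ lie in a common $K_i$, and cost $\norm{u-v}$ otherwise. Let $\tilde d(u,v)$ be the least cost of a sequence of steps from $u$ to $v$. One free step in each $K_i$ suffices, so
\[
\tilde d(u,v)\le\norm{u-v}\le\tilde d(u,v)+5J\ell .
\]
Extend $\tilde d$ to configurations by the formula defining $d_S$. Inner particles move at no cost, so $A(\x)\subseteq\{\tilde d(\x,\cdot)\le R\}$.

We apply Lemma~\ref{conf} with $p=\lceil mR\rceil$ and $b=b_N$. By \eqref{param} and \eqref{standing},
\begin{equation}\label{logT}
\log(1+hT)\le3L^\beta+m\le7m\ell^{\tau+\eps},\qquad\log L\le m\ell^{\tau+\eps}.
\end{equation}
Consequently, with $m'=m(1-\ell^{-\eps})$,
\[
L^{dN}(e^{-p}+2hTb_N)\le e^{-m(R-CN^2\ell^{\tau+\eps})}\le e^{-m'(R+1)},
\]
because $N^2\ell^{\tau+\eps}/R\le C\ell^{\tau+4\eps-1}\le C\ell^{-2\eps}$. Hence $Q_\Lambda\le L^{dN}e^{-m'(d_S-6Nr)}$. Finally, by \eqref{param},
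\[
6Nr+\frac{dN\log L}{m'}\le C\ell^{1+\beta(\gamma-1)+\eps}\le L^\tau .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{msa}}
We take $C_*\ge1/\eps$ large. Then $L_0\ge2^{C_*}$ is large, $N,R\le L_0^\eps$, and $m\ge8/R\ge8L_0^{-\eps}$.

Let $\Lambda$ be a box of side $L=L_0$, and let $\delta=L^{-(C_1+5d)N}$. With probability at least $1-2L^{-5d}$ it is both $(m,R)$-slow and $(R,\delta)$-separated. In that case we use Lemma~\ref{conf} with $r=R$, $\tilde d=d_S$, $A(\x)=B_R(\x)$ and $p=\lceil mR\rceil$. By Lemma~\ref{leak}(ii) we may take $b=(1+hT)^3e^{-mR}$. By \eqref{crithyp},
\[
L^{dN}(e^{-p}+2hTb)\le L^{CN}(mR)^4e^{-mR}\le e^{-mR/2}\le e^{-m(R+1)/4}.
\]
Since $L^{dN}\le e^{mR/4}$ and $7NR\le L^\tau$, the box is $\frac m4$-localizing.

Set $m_0=m/4$ and $m_{j+1}=m_j(1-L_j^{-\eps})$, so that $m_j\ge m/8$. Let $\pi_j$ be the probability that a box of side $L_j$ is not $m_j$-localizing, and let
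\[
a_j=4d\,(L_j/L_0)^\beta\log L_0 .
\]
Then $a_j\ge4d\log L_j$, and we have shown that $\pi_0\le e^{-a_0}$. Suppose $\pi_j\le e^{-a_j}$. Lemma~\ref{step}, independence and Lemma~\ref{wegner} give
\[
\pi_{j+1}\le(L_{j+1}^d\pi_j)^J+L_{j+1}^{C_1N}e^{-2L_{j+1}^\beta}\le e^{-Ja_j/2}+e^{-L_{j+1}^\beta}\le2e^{-2a_{j+1}}\le e^{-a_{j+1}},
\]
where we used $L_{j+1}\le L_j^2$. This proves the proposition. \qed

\section{Slow boxes at large disorder}\label{secslow}

Constants may now depend on $\widetilde U$ as well. For an operator $X(\omega)$ defined on a closed set $\Omega\subseteq(\supp\rho)^\Lambda$, we set
\[
\abs X_\Omega=\sup_\Omega\norm X+\Lip_\Omega X,
\]
with the Lipschitz constant taken in the sup norm of $\omega$. This norm is submultiplicative, and $\abs{1/f}_\Omega\le\theta^{-1}+\theta^{-2}\Lip_\Omega f$ if $f$ is diagonal with entries of modulus at least $\theta$. We write $\hat n_u$ for the number of particles at $u$, and $H_\Lambda=\lambda V+W$, where $V=\sum_u\omega_u\hat n_u$ and $W$ is not random.

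\subsection{The chain}
Let $d=1$. Put $q=2$ for fermions and $q=N+1$ for bosons.

\begin{proposition}\label{kam}
There is a constant $C_2$ with the following property. Let $\Lambda\subset\Z$ be a union of intervals that are more than $r_0$ apart, and let $M\ge\max\{\abs\Lambda,N\}$. Suppose that $\log\lambda\ge C_2(\log M+\log N\log q)$, and set $\mu=\frac{\log\lambda}{16(r_0+1)}$. Then there is a closed set $\Omega$ with $\P(\Omega)\ge1-M^{-5}$ on which, for every $n\le N$,
\[
\cU H_\Lambda\cU^*=\lambda(V+Z)+F,
\]
where:
\begin{enumerate}[(i)]
\item $Z$ is diagonal, $\abs Z_\Omega\le\frac14$, and $\norm F\le\lambda^{-N}$.
\item $\cU$ is unitary, $\norm{\cU-1}\le\lambda^{-1/2}$, and $\norm{e^{2\mu\varphi}\cU^{\pm1}e^{-2\mu\varphi}}\le e$ for every function $\varphi=d_S(\x,\cdot)$.
\end{enumerate}
\end{proposition}

We work on $\bigotimes_{u\in\Lambda}\C^q$, with the basis of occupation numbers. Let $a_u|s\rangle=\sqrt s\,|s-1\rangle$ at the site $u$. On the sector with $n\le N$ particles,
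\[
W=-\sum_{\abs{u-v}=1}a_u^*a_v+\tfrac12\sum_{u,v}\widetilde U(u-v)\,\hat n_u(\hat n_v-\delta_{uv}).
\]
For fermions this holds because nearest neighbor hops preserve the order of the particles.

An \emph{interaction} is a family $X=(X_I)$ indexed by the intervals $I$ of $\Z$ contained in $\Lambda$, where $X_I$ acts on the sites in $I$ and conserves the number of particles. We also write $X$ for $\sum_IX_I$, and set
\[
\norm X_\kappa=\sum_Ie^{\kappa\abs I}\abs{X_I}_\Omega .
\]
Adjoints and diagonal parts are taken term by term. Assigning $[X_I,Y_J]$ to $I\cup J$ when $I\cap J\neq\emptyset$, we get $\norm{[X,Y]}_\kappa\le2\norm X_\kappa\norm Y_\kappa$.

The following lemma solves the homological equation with a loss in $\kappa$ that does not depend on $\kappa$.

\begin{lemma}\label{homol}
Let $0<\theta<1$ and $\kappa\ge30\log q$. Let $Z$ and $F$ be self-adjoint interactions on $\Omega$, where $Z$ is diagonal, $\norm Z_\kappa\le\theta^2/8$, and $F$ has zero diagonal part. Then there are a closed set $\Omega'\subseteq\Omega$ with $\P(\Omega\setminus\Omega')\le4\norm\rho_\infty\theta\abs\Lambda$, and a skew-adjoint interaction $G$ on $\Omega'$, such that
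\[
[V+Z,G]=F,\qquad\norm G_{\kappa-30\log q}\le4\theta^{-2}\norm F_\kappa .
\]
\end{lemma}

\begin{proof}
Fix an interval $I$ and distinct occupation patterns $\alpha,\alpha'$ on $I$. Let $Y=|\alpha\rangle\langle\alpha'|$, extended by the identity outside $I$. Then $[V+Z,Y]=fY$, where $f$ is the following function of the occupation numbers $\eta$ outside $I$:
\[
f(\eta)=\sum_{u\in I}(\alpha_u-\alpha'_u)\omega_u+\sum_{J\cap I\ne\emptyset}\bigl(Z_J(\alpha,\eta)-Z_J(\alpha',\eta)\bigr).
\]
Let $w=\lfloor9\abs I\log q/\kappa\rfloor$. Let $I^+$ be the largest interval in $\Lambda$ that contains $I$ and stays within distance $w$ of it, so that $\abs{I^+}\le2\abs I$. Write $f=f^0+f^1$, where $f^1$ collects the terms with $J\not\subseteq I^+$.

We define $\Omega'$ by requiring $\abs{f^0(\eta)}\ge\theta q^{-4\abs I}$ for all $I,\alpha,\alpha',\eta$. For each $I$ these are at most $q^{3\abs I}$ conditions. Consider one of them, and choose $u$ with $\alpha_u\ne\alpha_u'$. When only $\omega_u$ varies, $f^0(\eta)$ is a linear function with slope at least $1$ in modulus, plus a function with Lipschitz constant at most $\frac12$. The condition therefore fails on a set of values of $\omega_u$ of diameter at most $4\theta q^{-4\abs I}$. Since $\sum_Iq^{-\abs I}\le\abs\Lambda$, the bound on $\P(\Omega\setminus\Omega')$ follows. As $\Lip f^0\le(q-1)\abs I+\frac12$, we also have
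\[
\abs{1/f^0}_{\Omega'}\le2\theta^{-2}q^{9\abs I}.
\]

Consider sums $g=\sum_Kg_K$ over intervals $K\supseteq I^+$, where $g_K$ is a function of the occupation numbers in $K\setminus I$. The norm
\[
\norm g^+=\sum_Ke^{\kappa\abs{K\setminus I^+}}\abs{g_K}_{\Omega'}
\]
is submultiplicative. An interval $J$ that contributes to $f^1$ has at least $w+1$ sites in $I^+$. Hence
\[
\norm{f^1}^+\le2e^{-\kappa(w+1)}\norm Z_\kappa\le\tfrac14\theta^2q^{-9\abs I},
\]
so $\norm{f^1/f^0}^+\le\frac12$. The Neumann series gives $\norm{1/f}^+\le4\theta^{-2}q^{9\abs I}$.

Set
\[
G=\sum_I\sum_{\alpha\ne\alpha'}\langle\alpha|F_I|\alpha'\rangle\,f^{-1}Y,
\]
with each term of the Neumann series assigned to its interval $K$. Then $[V+Z,G]=F$. Exchanging $\alpha$ and $\alpha'$ changes the signs of $f^0$ and $f^1$, so $G$ is skew-adjoint. There are at most $q^{2\abs I}$ pairs $\alpha,\alpha'$, and $e^{\kappa\abs{I^+\setminus I}}\le q^{18\abs I}$. The norm bound follows because $2+9+18\le30$.
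\end{proof}

\begin{proof}[Proof of Proposition~\ref{kam}]
Let $S=\lceil\log_2(4N)\rceil$ and $\theta=cM^{-7}$, where $c<1$ is so small that $4\norm\rho_\infty\theta MS\le M^{-5}$. Set
\[
\kappa_s=4\mu-30s\log q,\qquad e_s=\tfrac1{64}\theta^2\lambda^{-2^{s-1}}.
\]
For $C_2$ large we have $\kappa_S\ge2\mu\ge30\log q$ and $\sum_se_s\le\theta^2/8$. The terms of $W$ involve intervals of at most $r_0+1$ sites, so
\[
\norm{W/\lambda}_{\kappa_0}\le CMN^2\lambda^{-3/4}\le e_0 .
\]

We construct closed sets $\Omega_s$ on which $H_\Lambda/\lambda$ is unitarily equivalent to $V+Z_s+F_s$, with $Z_s$ diagonal, $\norm{Z_s}_{\kappa_s}\le\sum_{i<s}e_i$ and $\norm{F_s}_{\kappa_s}\le e_s$. We begin with $\Omega_0=(\supp\rho)^\Lambda$, $Z_0=0$ and $F_0=W/\lambda$.

Given step $s<S$, let $F_s^{\rm d}$ be the diagonal part of $F_s$, and let $F_s^{\rm o}=F_s-F_s^{\rm d}$. Their norms are at most $e_s$ and $2e_s$. Lemma~\ref{homol} provides $\Omega_{s+1}$ and $G_s$ with $[V+Z_s,G_s]=F_s^{\rm o}$ and $\norm{G_s}_{\kappa_{s+1}}\le8\theta^{-2}e_s$. Conjugation by $e^{G_s}$ produces $V+Z_{s+1}+F_{s+1}$, where $Z_{s+1}=Z_s+F_s^{\rm d}$ and
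\[
F_{s+1}=\sum_{j\ge1}\frac{(\ad G_s)^jF_s}{j!}-\sum_{j\ge1}\frac{(\ad G_s)^jF_s^{\rm o}}{(j+1)!}.
\]
Therefore $\norm{F_{s+1}}_{\kappa_{s+1}}\le8\norm{G_s}_{\kappa_{s+1}}e_s\le64\theta^{-2}e_s^2=e_{s+1}$.

Take $\Omega=\Omega_S$, $Z=Z_S$, $F=\lambda F_S$ and $\cU=e^{G_{S-1}}\cdots e^{G_0}$. Part (i) holds since $\lambda e_S\le\lambda^{1-2N}$. We also have $\sum_s\norm{G_s}_{2\mu}\le\lambda^{-1/2}$, which bounds $\norm{\cU-1}$.

A term $X$ of $G_s$ with interval $I$ changes the integer valued function $\varphi$ by at most $\abs I$. Thus $z^\varphi Xz^{-\varphi}$ is a Laurent polynomial in $z$ of degree at most $\abs I$, and its norm is $\norm X$ on the unit circle. By the maximum principle, $\norm{e^{2\mu\varphi}Xe^{-2\mu\varphi}}\le e^{2\mu\abs I}\norm X$. This gives the last bound in (ii).
\end{proof}

\subsection{Arbitrary dimension}
Let $\Lambda$ be a box of side $L\ge N$. Let $d_1\ge d_S$ be the graph distance on $\cX_n(\Lambda)$ for the adjacency relation, and put $\mu=\frac14\log\lambda$. We denote by $\norm X_{(\mu)}$ the operator norm of the matrix $\abs{X(\x,\y)}e^{\mu d_1(\x,\y)}$. This norm is submultiplicative.

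\begin{lemma}\label{normal}
There are constants $C,c>0$ with the following property. Let $\lambda\ge L^C$ and $\delta=\exp(-c\log^2\lambda)$. Then there is a closed set $\Omega$ with $\P(\Omega)\ge1-L^{-6d}$ on which, for every $n\le N$, we have $\cU H_\Lambda\cU^*=\lambda(V+Z)+F$, where $\cU$ is unitary, $Z$ is diagonal, and
\[
\abs Z_\Omega\le\lambda^{-1/2},\qquad\norm F_{(\mu)}\le\tfrac12\delta,\qquad\norm{\cU^{\pm1}}_{(\mu)}\le e .
\]
\end{lemma}

\begin{proof}
Call a set of sites connected if it becomes so when sites within distance $r_0$ are joined. Let $\cL_j$ be the span of the products of operators $\hat n_u$ and at most $j$ nearest neighbor hops $a_u^*a_v$, with all indices in a connected set of at most $2j$ sites. Here $a_u$ is the fermionic or bosonic annihilation operator. Products on disjoint sets commute, so $[\cL_i,\cL_j]\subseteq\cL_{i+j}$. Also $W\in\cL_1$ and $[V,\cL_j]\subseteq\cL_j$.

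For $\nu\in\Z^\Lambda$, let $X^\nu$ be the part of $X$ that changes the occupation numbers by $\nu$. Then $[V,X^\nu]=(\nu\cdot\omega)X^\nu$, and $X\mapsto X^\nu$ preserves $\cL_j$. If $X\in\cL_i$ with $i\le j$ and $X^\nu\neq0$, then $\norm\nu_1\le2j$ and $\nu$ is supported in a connected set of at most $2j$ sites. There are at most $L^de^{C_0j}$ such vectors, with $C_0=C_0(d,r_0)$.

Let $j_0=\lfloor\log\lambda/(100C_0)\rfloor$ and $\theta=\lambda^{-1/40}$. Define $\Omega$ by requiring $\abs{\nu\cdot\omega}\ge\theta$ for all such nonzero vectors with $j=j_0$. Then
\[
\P(\Omega^c)\le2\norm\rho_\infty\theta L^d\lambda^{1/100}\le L^{-6d},\qquad\abs{1/(\nu\cdot\omega)}_\Omega\le3j_0\theta^{-2}.
\]
We use the submultiplicative norm $\norm X_*=\sum_\nu\abs{X^\nu}_\Omega$. We have $\norm V_*+\norm W_*\le B$, where $B$ is a constant multiple of $L^dN^2$. Put $K=\lambda^{1/10}$, so that $K\ge18Bj_0^3\theta^{-2}$.

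For $j=1,\dots,j_0$ we define skew-adjoint operators $G_j\in\cL_j$ with $\norm{G_j}_*\le K^{2j-1}$. Let $G_{<j}=\sum_{i<j}g^iG_i$ for $g\in\C$. Let $Y_j\in\cL_j$ be the coefficient of $g^j$ in $e^{\ad G_{<j}}(V+gW)$, which is also the coefficient of $g^j$ in
\[
(e^{\ad G_{<j}}-1-\ad G_{<j})V+g\,e^{\ad G_{<j}}W .
\]
On the circle $\abs g=K^{-2}$ we have $\norm{G_{<j}}_*\le j_0/K$, so this expression has norm at most $6Bj_0^2K^{-2}$. By Cauchy's estimate, $\norm{Y_j}_*\le6Bj_0^2K^{2j-2}$. Since $Y_j$ is self-adjoint,
\[
G_j=\sum_{\nu\ne0}\frac{Y_j^\nu}{\nu\cdot\omega}
\]
has the required properties, and $Y_j+[G_j,V]=Y_j^0$ is diagonal.

Let $G(g)=\sum_{j\le j_0}g^jG_j$, and write $e^{\ad G(g)}(V+gW)=V+\sum_{j\ge1}g^j\Phi_j$. Then $\Phi_j\in\cL_j$, the $\Phi_j$ with $j\le j_0$ are diagonal, and $\norm{\Phi_j}_*\le2BK^{2j}$ by Cauchy's estimate. We take
\[
\cU=e^{G(1/\lambda)},\qquad Z=\sum_{j\le j_0}\lambda^{-j}\Phi_j,\qquad F=\sum_{j>j_0}\lambda^{1-j}\Phi_j .
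\]
Each $X^\nu$ has at most one nonzero entry in each row and column, so $\norm X_{(\mu)}\le e^{\mu j}\norm X_*$ for $X\in\cL_j$. Since $K^2e^\mu/\lambda\le\lambda^{-1/2}$, we get
\[
\norm{G(1/\lambda)}_{(\mu)}\le1,\qquad\abs Z_\Omega\le4BK^2/\lambda,\qquad\norm F_{(\mu)}\le\lambda^{2-(j_0+1)/2}.
\]
The lemma follows with $c=1/(400C_0)$.
\end{proof}

We now fix an integer $p$ and take $L=N^p$. With $C_3=48+32d+16C_*$, we set
\begin{equation}\label{ks}
k=\Bigl\lceil C_3\Bigl(1+\frac{N\log L}{\log\lambda}\Bigr)\Bigr\rceil,\qquad s=\Bigl\lceil\frac{20dN\log L}{\log(1/\delta)}\Bigr\rceil .
\end{equation}
Assume \eqref{third}. By choosing the constant there large, depending on $p$, we make the three ratios
\begin{equation}\label{ratios}
\frac{\log L}{\log\lambda},\qquad\frac{k\log N}{\log^2\lambda},\qquad\frac{s\log N}{\log\lambda}
\end{equation}
as small as we wish. We then also have $k\le3C_3N$ and $s\le N$.

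Let $\cD=\lambda(V+Z)$ and $\cR_E=\{\x:\abs{\cD(\x)-E}\le\delta\}$. A set of configurations is $k$-connected if it becomes connected when elements with $d_1\le k$ are joined. The next lemma plays the role of Bourgain's bound on chains of singular sites \cite{B}. The count of points in an affine subspace is Odlyzko's \cite{O}.

\begin{lemma}\label{rank}
There is an event $\Omega'\subseteq\Omega$ with $\P(\Omega\setminus\Omega')\le L^{-6d}$ on which, for all $n\le N$ and $E\in\R$, every $k$-connected subset of $\cR_E$ has $d_S$-diameter at most $2k^2s$.
\end{lemma}

\begin{proof}
We regard configurations as vectors in $\R^\Lambda$. Suppose that a $k$-connected set $A\subseteq\cR_E$ has affine dimension at least $s$, and choose $\x_0\in A$. For $i=1,\dots,s$, connectedness provides $\x_i,\y_i\in A$ with $d_1(\x_i,\y_i)\le k$, such that $\y_i$ lies in the affine span of $\x_0,\dots,\x_{i-1}$ and $\x_i$ does not. A point of this span is determined by $i-1$ suitable coordinates, so the span contains at most $(N+1)^s$ configurations. The number of possible sequences is therefore at most
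\[
NL^{dN}\bigl((N+1)^s(2dN+1)^k\bigr)^s .
\]

Fix one sequence. The integer vectors $\nu_i=\x_i-\y_i$ are linearly independent, $\norm{\nu_i}_1\le2k$, and
\begin{equation}\label{resonances}
\abs{\nu_i\cdot\omega+Z(\x_i)-Z(\y_i)}\le2\delta,\qquad i=1,\dots,s .
\end{equation}
Choose $s$ sites on which the $\nu_i$ form an invertible matrix. By Cramer's rule and \eqref{ratios}, its inverse has norm at most $(4k)^s\le\frac14\lambda^{1/2}$ on $\ell^\infty$. If $\omega,\omega'\in\Omega$ satisfy \eqref{resonances} and agree off these sites, then
\[
\norm{\omega-\omega'}_\infty\le\tfrac14\lambda^{1/2}\bigl(4\delta+2\lambda^{-1/2}\norm{\omega-\omega'}_\infty\bigr),
\]
so $\norm{\omega-\omega'}_\infty\le2\lambda^{1/2}\delta$. Hence \eqref{resonances} holds on a subset of $\Omega$ of probability at most $(2\norm\rho_\infty\lambda^{1/2}\delta)^s$. By \eqref{ratios} and \eqref{ks}, the sum over all sequences is at most $NL^{dN}\delta^{s/2}\le L^{-6d}$. Let $\Omega'$ be the part of $\Omega$ where no sequence satisfies \eqref{resonances}.

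On $\Omega'$, a $k$-connected set $A\subseteq\cR_E$ has affine dimension less than $s$. The differences of its elements are thus spanned by fewer than $s$ vectors, each supported on at most $2k$ sites. So the set $\Sigma$ of sites whose occupation varies over $A$ has at most $2ks$ elements. Split $\Sigma$ into components by joining sites within distance $k$. Each component has diameter at most $2k^2s$.

Let $\x,\y\in A$ be linked by at most $k$ hops. The edges used by these hops form connected graphs of diameter at most $k$. Each such graph keeps its number of particles and meets at most one component of $\Sigma$. Thus $\x$ and $\y$ have the same number of particles in each component. By connectedness this is true for all elements of $A$, and they agree off $\Sigma$. The bound on the diameter follows.
\end{proof}

\begin{proposition}\label{slowd}
Let $R=2k^2s+4k$ and $m=\mu k/(4R)$. On $\Omega'$ the box $\Lambda$ is $(m,R)$-slow.
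\end{proposition}

\begin{proof}
Let $H'=\cD+F$. Fix $\x$ and $z\notin\sigma(H')$, and set
\[
E=\operatorname{Re}z,\qquad\eta=\dist(z,\sigma(H')),\qquad\psi=(H'-z)^{-1}\delta_\x .
\]
Let $A$ be the $k$-connected component of $\x$ in $\cR_E\cup\{\x\}$. By Lemma~\ref{rank}, $A\subseteq B_{2k^2s+k}(\x)$. The collar $\Gamma=\{0<d_1(\cdot,A)\le k\}$ does not meet $\cR_E\cup\{\x\}$, so $\abs\psi\le\delta^{-1}\abs{F\psi}$ on $\Gamma$.

Let $w=\exp(-\mu\abs{d_1(\cdot,A)-k/2})$. Then
\[
\norm{P_\Gamma w\psi}\le\delta^{-1}\norm F_{(\mu)}\norm{w\psi}\le\tfrac12\norm{w\psi}.
\]
Outside $\Gamma$ we have $w\le e^{-\mu k/2}$, so $\norm{w\psi}\le2e^{-\mu k/2}/\eta$.

Let $\chi$ be the indicator function of $\{d_1(\cdot,A)>k/2\}$. If $\chi(\y)\ne\chi(\y')$, then $e^{\mu d_1(\y,\y')}w(\y')\ge1$. Hence $\norm{[F,\chi]\psi}\le\norm F_{(\mu)}\norm{w\psi}$. Since $(H'-z)\chi\psi=[F,\chi]\psi$, we conclude that
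\[
\norm{P_{\{d_S(\x,\cdot)\ge R-2k\}}(H'-z)^{-1}\delta_\x}\le\norm{\chi\psi}\le\eta^{-2}e^{-\mu k/2}.
\]
Integrate $e^{-itz}(H'-z)^{-1}$ over the curve at distance $(1+\abs t)^{-1}$ from the convex hull of $\sigma(H')$. Its length is at most $\lambda^2$, so
\[
\norm{P_{\{d_S(\x,\cdot)\ge R-2k\}}e^{-itH'}\delta_\x}\le\lambda^2(1+\abs t)^2e^{-\mu k/2}.
\]

Up to an error of norm at most $e^{1-\mu k}$, the vector $\cU\delta_\x$ is supported in $B_k(\x)$. For $d_S(\x,\y)\ge R$ it follows that
\[
\abs{\scal{\delta_\y,e^{-itH_\Lambda}\delta_\x}}\le2e^{1-\mu k}+L^{dN}\lambda^2(1+\abs t)^2e^{-\mu k/2}.
\]
The sum over $\y$ is at most $\lambda^3L^{2dN}(1+\abs t)^2e^{-\mu k/2}$. By \eqref{ks}, $\lambda^3L^{2dN}\le e^{\mu k/4}$.
\end{proof}

\section{Localization}\label{secloc}

\subsection{Proof of Theorem~\ref{criterion}}
We use Proposition~\ref{msa}, and write
\[
m'=m/8,\qquad R_j=\lfloor L_j/(10N)\rfloor,\qquad\delta_j=e^{-2L_j^\beta}.
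\]
Balls of configurations are now taken in $\cX_n(\Z^d)$. We say that $\x$ is $j$-good if all boxes of side $L_j$ containing one of its particles are $m'$-localizing. We say that $\x$ is $(j,E)$-resonant if $\dist(E,\sigma(H_{B_{R_j}(\x)}))<\delta_j$.

Let $\Lambda$ be $\Z^d$ or a box containing the $L_j$-neighborhood of $\x$, and let $H_\Lambda\psi=E\psi$. Suppose that $\x$ is $j$-good and not $(j,E)$-resonant. Lemmas~\ref{local} and~\ref{clusters}, with $p=\lceil m'R_j\rceil$ and the estimates in \eqref{logT}, give
\begin{equation}\label{onestep}
\abs{\psi(\x)}\le L_j^{-dN}e^{-m'(R_j+1)/2}\,\norm{P_{B_{R_j+1}(\x)}\psi}.
\end{equation}
Note that $\#B_{R_j+1}(\x)\le L_j^{dN}$.

\subsubsection*{Dynamical localization}
Let $s=d_S(\x,\y)\ge L_0$, and choose $j$ with $L_j\le s<L_{j+1}$. Consider the event that $\x$ and $\y$ are $j$-good, and that there is no $E$ for which both are $(j,E)$-resonant. By Proposition~\ref{msa} and Lemma~\ref{wegner}, it fails with probability at most
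\[
2NL_j^de^{-(L_j/L_0)^\beta}+e^{-L_j^\beta}.
\]
On this event, let $\Lambda$ be a large box and $\{\psi_a\}$ an orthonormal eigenbasis of $H_\Lambda$. For each $a$, the bound \eqref{onestep} holds at $\x$ or at $\y$. Since $\sum_a\norm{P_B\psi_a}^2=\#B$, the Cauchy--Schwarz inequality gives, for $\abs g\le1$,
\[
\abs{\scal{\delta_\y,g(H_\Lambda)\delta_\x}}\le\sum_a\abs{\psi_a(\x)\psi_a(\y)}\le e^{-m'R_j/2}\le e^{-L_j^\beta}.
\]
Letting $\Lambda\uparrow\Z^d$, we get the same bound for $H$ and continuous $g$, and hence for Borel $g$. Therefore
\[
\E\Bigl\{\sup_{\abs g\le1}\abs{\scal{\delta_\y,g(H)\delta_\x}}\Bigr\}\le4NL_j^de^{-(L_j/L_0)^\beta}.
\]
If $s\ge L_0^{C_*}$, then $N\le L_0\le s^{1/C_*}$ and $L_j\ge(s/2)^{1/\gamma}$. There are at most $(2s+1)^{dN}$ configurations $\y$ at distance $s$ from $\x$. Since $\beta/\gamma>\zeta$, summing over $\y$ gives \eqref{dynloc} for $D\ge L_0^{C_*}$, provided $C_*$ is large.

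\subsubsection*{Anderson localization}
By \eqref{dynloc}, almost surely every orbit $\{e^{-itH}\delta_\x\}_{t\in\R}$ is precompact. Hence $H$ has pure point spectrum.

By the Borel--Cantelli lemma, the following holds almost surely for all large $j$. All configurations with $\norm\x\le L_j^5$ are $j$-good, and no two of them at distance at least $L_j$ are $(j,E)$-resonant for the same $E$.

Let $H\psi=E\psi$ with $\norm\psi=1$, and choose $\x_0$ with $\psi(\x_0)\ne0$. By \eqref{onestep}, $\x_0$ is $(j,E)$-resonant for all large $j$. Let $L_j^2\le\norm\x<L_{j+1}^2\le L_j^4$ with $j$ large. Every $\y$ within distance $\frac12\norm\x$ of $\x$ satisfies $\norm\y\le L_j^5$ and $d_S(\y,\x_0)\ge L_j$, so \eqref{onestep} holds at $\y$. We can thus iterate \eqref{onestep} at least $\norm\x/(2R_j+2)$ times, and obtain $\abs{\psi(\x)}\le e^{-m'\norm\x/4}$. \qed

\subsection{Proof of Theorem~\ref{thmd}}
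In Proposition~\ref{slowd} we have $R\le CN^3$, with a constant independent of $p$. We choose $p$ so large that $N,R\le N^{p/C_*}$, and then fix the constant in \eqref{third}. By \eqref{ks},
\[
mR=\tfrac1{16}k\log\lambda\ge C_*N\log L .
\]
Also $\P(\Omega')\ge1-L^{-5d}$. Theorem~\ref{criterion} therefore applies with $L_0=L=N^p$, and $m\ge1/R\ge N^{-p}$. \qed

\subsection{Proof of Theorem~\ref{thmchain}}
Apply Proposition~\ref{kam} to a box of side $L_0=N^{C_*}$, with $M=L_0$. The diagonal operator $\cD=\lambda(V+Z)$ commutes with $\varphi=d_S(\x,\cdot)$. On $\Omega$ we thus have
\[
\norm{P_{\{\varphi\ge N\}}e^{-itH_\Lambda}\delta_\x}\le\norm{P_{\{\varphi\ge N\}}\cU^*e^{-it\cD}\cU\delta_\x}+\abs t\norm F\le e^{2-2\mu N}+\abs t\lambda^{-N}.
\]
So the box is $(\mu,N)$-slow. If the constant in the theorem is large, then $\mu\ge C_*\log L_0$. Theorem~\ref{criterion} gives (i), and it gives (ii) for $D\ge N^{C_*^2}$.

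It remains to prove (iii). Let $D=N^p$ and $M=D^2$, where $p\ge C_*^2$ is a large constant. Let $\Lambda$ consist of the sites within distance $2D$ of $\x$, with the gaps shorter than $r_0$ filled in. Then $\abs\Lambda\le M$. We take the constant in the theorem so large that Proposition~\ref{kam} applies to $\Lambda$, with $\mu\ge2\log M$.

Let $P=P_{\cX_n(\Lambda)}$ and
\[
\Xi=\sum_{\x'\in B_D(\x)}\sup_t\norm{(1-P)e^{-itH}\delta_{\x'}}.
\]
By (ii), $\E\,\Xi\le M^Ne^{-D^\zeta}\le M^{-3N}$ for $p$ large. On $\Omega$, the part of $\cU^*\delta_\x$ outside $B_D(\x)$ has norm at most $e^{1-2\mu D}\le M^{-3N}$. Therefore, for all $t$,
\begin{equation}\label{escape}
\norm{(1-P)e^{-itH}\cU^*\delta_\x}\le\Xi+M^{-3N},\qquad\norm{(1-P)H\cU^*\delta_\x}\le hM^{-3N}.
\end{equation}

Set $Y=\cU Pe^{-itH}P\cU^*$, an operator on $\ell^2(\cX_n(\Lambda))$. We have
\[
[\cD,Y]=\cU\bigl(Pe^{-itH}(1-P)HP-PH(1-P)e^{-itH}P\bigr)\cU^*-[F,Y].
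\]
By \eqref{escape} and $\norm F\le M^{-3N}$,
\[
\norm{[\cD,Y]\delta_\x}\le4h(\Xi+M^{-3N}),\qquad\norm{Y\delta_\x}\ge1-\Xi-M^{-3N}.
\]

If $\y\ne\x$, there is a site $u$ with $\y(u)\ne\x(u)$. As a function of $\omega_u$ on $\Omega$, the difference $\cD(\y)-\cD(\x)$ has difference quotients at least $\frac12$ in modulus. So, outside a subset of $\Omega$ of probability at most $4\norm\rho_\infty M^{-N}$, we have $\abs{\cD(\y)-\cD(\x)}\ge M^{-2N}$ for all $\y\neq\x$ in $\cX_n(\Lambda)$. Since
\[
[\cD,Y](\y,\x)=(\cD(\y)-\cD(\x))\,Y(\y,\x),
\]
the part of $Y\delta_\x$ orthogonal to $\delta_\x$ then has norm at most $4hM^{2N}(\Xi+M^{-3N})$. Finally, $Y(\x,\x)$ differs from $\scal{\delta_\x,e^{-itH}\delta_\x}$ by at most $2\lambda^{-1/2}$. We conclude that, for all $t$,
\[
1-\abs{\scal{\delta_\x,e^{-itH}\delta_\x}}\le2\lambda^{-1/2}+5hM^{2N}(\Xi+M^{-3N}).
\]
The left side of \eqref{freeze} is therefore at most
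\[
M^{-5}+4\norm\rho_\infty M^{-N}+2\lambda^{-1/2}+10hM^{-N},
\]
which is less than $1/N$ for $p$ large. \qed

\begin{thebibliography}{AGKL}

\bibitem[AW]{AW} Aizenman, M., Warzel, S.: Localization bounds for multiparticle systems. Commun. Math. Phys. \textbf{290}, 903--934 (2009)

\bibitem[AGKL]{AGKL} Altshuler, B.L., Gefen, Y., Kamenev, A., Levitov, L.S.: Quasiparticle lifetime in a finite system: a nonperturbative approach. Phys. Rev. Lett. \textbf{78}, 2803--2806 (1997)

\bibitem[BAA]{BAA} Basko, D.M., Aleiner, I.L., Altshuler, B.L.: Metal--insulator transition in a weakly interacting many-electron system with localized single-particle states. Ann. Phys. \textbf{321}, 1126--1205 (2006)

\bibitem[B]{B} Bourgain, J.: Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schr\"odinger equations. Ann. of Math. \textbf{148}, 363--439 (1998)

\bibitem[BM]{BM} Bringmann, B., Mendelson, D.: An eigensystem approach to Anderson localization for multi-particle systems. arXiv:2010.03669

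\bibitem[C]{C} Chulaevsky, V.: A remark on charge transfer processes in multi-particle systems. arXiv:1005.3387

\bibitem[CS1]{CS1} Chulaevsky, V., Suhov, Y.: Eigenfunctions in a two-particle Anderson tight binding model. Commun. Math. Phys. \textbf{289}, 701--723 (2009)

\bibitem[CS2]{CS2} Chulaevsky, V., Suhov, Y.: Multi-particle Anderson localisation: induction on the number of particles. Math. Phys. Anal. Geom. \textbf{12}, 117--139 (2009)

\bibitem[CS3]{CS3} Chulaevsky, V., Suhov, Y.: Efficient Anderson localization bounds for large multi-particle systems. arXiv:1404.3978

\bibitem[DGHP]{DGHP} De Roeck, W., Giacomin, L., Huveneers, F., Pro\'sniak, O.: Absence of normal heat conduction in strongly disordered interacting quantum chains. arXiv:2408.04338

\bibitem[DHMP]{DHMP} De Roeck, W., Huveneers, F., Meeus, B., Pro\'sniak, O.: Rigorous and simple results on very slow thermalization, or quasi-localization, of the disordered quantum chain. arXiv:2308.08462

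\bibitem[DK]{DK} von Dreifus, H., Klein, A.: A new proof of localization in the Anderson tight binding model. Commun. Math. Phys. \textbf{124}, 285--299 (1989)

\bibitem[EK1]{EK1} Elgart, A., Klein, A.: An eigensystem approach to Anderson localization. J. Funct. Anal. \textbf{271}, 3465--3512 (2016)

\bibitem[EK2]{EK2} Elgart, A., Klein, A.: Many-body localization for the random XXZ spin chain in fixed energy intervals. arXiv:2602.01441

\bibitem[GK]{GK} Germinet, F., Klein, A.: Bootstrap multiscale analysis and localization in random media. Commun. Math. Phys. \textbf{222}, 415--448 (2001)

\bibitem[I]{I} Imbrie, J.Z.: On many-body localization for quantum spin chains. J. Stat. Phys. \textbf{163}, 998--1048 (2016)

\bibitem[KN]{KN} Klein, A., Nguyen, S.T.: The bootstrap multiscale analysis for the multi-particle Anderson model. J. Stat. Phys. \textbf{151}, 938--973 (2013)

\bibitem[MLL]{MLL} McDonough, B.T., Lemm, M., Lucas, A.: Non-perturbatively slow spread of quantum correlations in non-resonant systems. arXiv:2510.11831

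\bibitem[O]{O} Odlyzko, A.M.: On subspaces spanned by random selections of $\pm1$ vectors. J. Combin. Theory Ser. A \textbf{47}, 124--133 (1988)

\end{thebibliography}
\end{document}
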